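\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,tcolorbox}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\de}{\mathsf{d}}
\newcommand{\asi}{\mathsf{asi}}
\newcommand{\si}{\mathsf{si}}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The Local Lemma up to Shearer's bound]{Borel, measurable, and distributed versions of the Local Lemma up to Shearer's bound}
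\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bernshteyn and Weilacher proved a Borel Lov\'asz Local Lemma for graphs of finite asymptotic separation index under the criterion $p(d+1)^8\leq 2^{-15}$. We show that $p<(d-1)^{d-1}/d^d$ suffices. This threshold is optimal, and the range includes the classical criterion $ep(d+1)\leq 1$. For constraints of bounded size we also settle the case of equality: it suffices if and only if $d\geq 3$. In the same range, we prove the measurable and Baire-measurable Local Lemmas with no assumption on the graph, confirming a conjecture of Bernshteyn and Weilacher, and we give a randomized \LOCAL{} algorithm that runs in $(\log\log n)^{O(1)}$ rounds on instances of bounded degree.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Constraint satisfaction problems and the asymptotic separation index}

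Descriptive combinatorics asks when a combinatorial problem on an infinite graph has a solution that is Borel, or at least measurable. We study this question for the problems whose solvability is guaranteed by the Lov\'asz Local Lemma. Our notation follows \cite{BW}. An integer $q$ is identified with $\{0,\ldots,q-1\}$. For a graph $G$, we write $G[U]$ for the subgraph induced by $U$, and $G^R$ for the graph joining distinct vertices at distance at most $R$ in $G$.

\begin{defn}[Constraint satisfaction problems]
A \emph{constraint} $B$ on a set $X$ with range $q$ consists of a finite set $\dom(B)\subseteq X$ and a set of forbidden maps $\dom(B)\to q$. A coloring $f\colon X\to q$ \emph{violates} $B$ if its restriction to $\dom(B)$ is forbidden, and $\P[B]$ is the probability that a uniformly random coloring does so. A \emph{CSP} $\B\colon X\to^? q$ is a family of constraints, and a \emph{solution} is a coloring that violates none of them. The CSP is \emph{Borel} if $X$ is a standard Borel space and the family is Borel. Its \emph{width} is $\sup_B|\dom(B)|$, and it is \emph{bounded} if its width is finite.
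\end{defn}

Two graphs are attached to $\B$. The graph $G_\B$ on $X$ joins distinct points that lie in a common domain. The \emph{dependency graph} joins distinct constraints whose domains meet, and its maximum degree is denoted by $\de(\B)$. We let $\pr(\B)=\sup_B\P[B]$.

\begin{defn}[Asymptotic separation index \cite{CJMST}]
For a Borel graph $G$, let $\si(G)$ be the least $s\in\N$ such that $V(G)$ has a Borel partition $U_0\sqcup\dots\sqcup U_s$ with all components of all $G[U_i]$ finite, or $\infty$ if there is no such $s$. Set $\asi(G)=\sup_R\si(G^R)$.
\end{defn}

The bound $\asi(G)\leq 1$ holds for Borel graphs of polynomial growth \cite{BY1} and for Schreier graphs of free Borel actions of many groups of exponential growth \cite{CJMST}. It also holds for every locally finite Borel graph on a Polish space once an invariant meager set is removed \cite[Theorem 4.8(b)]{CJMST}.

\subsection{The Local Lemma and its Borel and measurable versions}

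The Lov\'asz Local Lemma \cite{EL}, or LLL, says that $\B$ has a solution whenever
\begin{equation}\label{eq:LLL}
e\,\pr(\B)\,(\de(\B)+1)\leq 1.
\end{equation}
Shearer \cite{She} found the exact threshold for dependency degree $d\geq 2$, namely
\[
p^*_d=\frac{(d-1)^{d-1}}{d^d}=\max_{0\leq t\leq 1}t(1-t)^{d-1}>\frac{1}{ed}.
\]
For Borel solutions to general bounded Borel CSPs, the correct criterion is the much more demanding $\pr\,2^{\de}<1$; see \cite[\S1.2]{BW}. Condition \eqref{eq:LLL} does suffice under subexponential growth, by a theorem of Cs\'oka, Grabowski, M\'ath\'e, Pikhurko, and Tyros \cite{CGMPT} that was extended by Bernshteyn and Yu \cite{BY2}. For finite asymptotic separation index, the following was known.

\begin{theo}[Bernshteyn--Weilacher \cite{BW}]
A Borel CSP $\B$ has a Borel solution if $\si(G_\B)\leq s<\infty$ and $\pr(\B)(\de(\B)+1)^{s+1}\leq e^{-s-1}$. It also has one if it is bounded, $\asi(G_\B)<\infty$, and $\pr(\B)(\de(\B)+1)^8\leq 2^{-15}$.
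\end{theo}

Even for $\asi(G_\B)=1$, this requires $\pr=O(\de^{-2})$. Bernshteyn, Bowen, and Weilacher \cite[\S5]{BBW} describe the sufficiency of \eqref{eq:LLL} as a major open question. We answer it, with the optimal bound.

\begin{tcolorbox}
\begin{theo}[Optimal Borel LLL for finite $\asi$]\label{theo:main}
Let $d\geq 2$ and let $\B$ be a Borel CSP with $\de(\B)\leq d$ and $\asi(G_\B)<\infty$. Then $\B$ has a Borel solution if either
\begin{enumerate}[label=\upshape(\roman*)]
\item $\pr(\B)<p^*_d$, or
\item $\pr(\B)\leq p^*_d$, $d\geq 3$, and $\B$ is bounded.
\end{enumerate}
\end{theo}
\end{tcolorbox}

\begin{prop}[Sharpness]\label{prop:sharp}
For all $d\geq 2$ and $p>p^*_d$, some finite CSP with $\de\leq d$ and $\pr\leq p$ has no solution. Moreover, some bounded Borel CSP $\B$ with $\de(\B)=2$, $\pr(\B)=p^*_2=1/4$, and $\asi(G_\B)\leq 1$ has no Borel solution.
\end{prop}

These two examples are variants of constructions of Shearer \cite{She} and Laczkovich \cite{Lac}. Together with Theorem~\ref{theo:main}, they decide every pair $(p,d)$ for bounded CSPs. For unbounded CSPs, the one case we leave open is $\pr(\B)=p^*_d$ with $d\geq 3$.

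Theorem~\ref{theo:main} comes from an asymmetric statement. Given weights $z=(z_B)_{B\in\B}$ and a finite subfamily $\A\subseteq\B$, let
\[
Z_\A(z)=\sum_{I}(-1)^{|I|}\prod_{B\in I}z_B,
\]
where $I$ ranges over the subsets of $\A$ that are independent in the dependency graph.

\begin{defn}[Shearer's condition]
Nonnegative weights $z$ satisfy \emph{Shearer's condition} if $Z_\A(z)>0$ for all finite $\A\subseteq\B$. The CSP $\B$ \emph{has slack} $\epsilon$ if the weights $(1+\epsilon)\P[B]$ satisfy Shearer's condition.
\end{defn}

\begin{tcolorbox}
\begin{theo}[Borel LLL under Shearer's condition]\label{theo:shearer}
Let $\B$ be a Borel CSP with $\de(\B)<\infty$ and positive slack. If $\asi(G_\B)<\infty$, or more generally if
\[
\liminf_{R\to\infty}\ \si(G_\B^R)\,\frac{\log R}{R}=0,
\]
then $\B$ has a Borel solution.
\end{theo}
\end{tcolorbox}

With no assumption on $G_\B$, Bernshteyn \cite[Theorem 2.20]{Ber} found measurable and Baire-measurable solutions to bounded Borel CSPs with $\pr(\de+1)^8\leq 2^{-15}$. Bernshteyn and Weilacher lowered the exponent to $2$ in the Baire-measurable case and conjectured that \eqref{eq:LLL} is enough in both cases \cite[\S1.2]{BW}. We confirm this conjecture.

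\begin{tcolorbox}
\begin{theo}[Measurable and Baire-measurable LLL]\label{theo:meas}
Let $\B\colon X\to^? q$ be a Borel CSP with $\de(\B)\leq d$, where $d\geq 2$. Suppose that $\B$ has positive slack, or that it satisfies \textup{(i)} or \textup{(ii)} of Theorem~\ref{theo:main}. Then $\B$ has a $\mu$-measurable solution for every Borel probability measure $\mu$ on $X$, and a Baire-measurable solution for every compatible Polish topology on $X$.
\end{theo}
\end{tcolorbox}

\subsection{Distributed algorithms}

In Linial's \LOCAL{} model \cite{Lin}, the $n$ vertices of $G_\B$ exchange messages with their neighbors in synchronous rounds. Each vertex knows $n$ and the constraints that involve it, and must output its own color. A randomized algorithm has to produce a solution with probability at least $1-1/n$.

For bounded degrees, the Moser--Tardos method gives $O(\log n)$ rounds under \eqref{eq:LLL} \cite{MT,CPS}, and the best lower bound is $\Omega(\log\log n)$ \cite{Bra}. The sublogarithmic algorithms we know of need much stronger criteria. Fischer and Ghaffari \cite{FG}, combined with \cite{RG}, achieve $(\log\log n)^{O(1)}$ rounds; the corrected analysis in \cite{GHMN} assumes $8pd^9<1$. Flin, Ghaffari, Halld\'orsson, Maus, and Nolin \cite{FGHMN} recently reached this running time for unbounded $d$ when $pd^{1000}<1$. For fixed $d$, we reach it at the optimal threshold.

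\begin{tcolorbox}
\begin{theo}[Distributed LLL up to Shearer's bound]\label{theo:local}
Fix positive integers $q$, $\ell$, $d$ and a real $\epsilon>0$. There is a randomized \LOCAL{} algorithm with running time $(\log\log n)^{O(1)}$ that solves CSPs on $n$ points with range $q$, width at most $\ell$, dependency degree at most $d$, and slack $\epsilon$. If $d\geq 3$, the slack assumption can be replaced by $\pr\leq p^*_d$.
\end{theo}
\end{tcolorbox}

\subsection{A combinatorial application}

Our results give access to applications of the LLL in which a polynomial loss is not affordable. Here is one example.

\begin{tcolorbox}
\begin{corl}[Borel independent complete sections]\label{corl:sections}
Let $H$ be a locally countable Borel graph with $\asi(H)<\infty$, and let $G_1$, $G_2$ be spanning Borel subgraphs of $H$. If $G_1$ has maximum degree at most $\Delta$, where $\Delta\geq 1$, and all components of $G_2$ have at least $4\Delta$ vertices, then some Borel $G_1$-independent set meets every component of $G_2$.
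\end{corl}
\end{tcolorbox}

This was proved with $2^{25}\Delta\log\Delta$ in place of $4\Delta$ in \cite{BW}. The conjecture made there that some linear bound suffices was confirmed in \cite{BBW}.

\section{Preliminaries}

\subsection{Conventions}

We allow a CSP to contain repeated constraints, but every point lies in only finitely many domains. Constraints with empty domain have probability $0$ under our hypotheses and are discarded. Points in no domain can be colored arbitrarily and are ignored.

We use two standard facts without comment. First, a Borel choice can be made from a Borel family of nonempty finite sets, by the Luzin--Novikov theorem. Second, a Borel graph of maximum degree $d<\infty$ has a Borel proper $(d+1)$-coloring and a Borel maximal matching \cite{KST}. On finite graphs of bounded degree, both objects can be computed in $O(\log^* n)$ rounds \cite{Lin}.

\subsection{Shearer's condition and pyramids}

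Write $N[B]$ for the closed neighborhood of $B$ in the dependency graph. We need the following facts from \cite{She} and \cite[Theorem 2.10 and \S5]{SS}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $z$ satisfies Shearer's condition, then so does every $z'$ with $0\leq z'\leq z$, and no $Z_\A$ vanishes on the closed complex polydisc with radii $z_B$.
\item\label{S2} If $d\geq 2$, $\de(\B)\leq d$, and $0\leq z_B<p^*_d$ for all $B$, then $z$ satisfies Shearer's condition.
\item\label{S3} The same conclusion holds if $0\leq z_B\leq x_B\prod_{A\in N[B]\setminus\{B\}}(1-x_A)$ for some numbers $x_B\in[0,1)$.
\end{enumerate}

A \emph{pyramid} of size $m\geq 1$ is a sequence $H=(B_1,\ldots,B_m)$ of constraints, with repetitions allowed, in which the domain of each term but the last meets the domain of a later term. Sequences are identified if they differ by swaps of consecutive terms with disjoint domains. We call $B_m$ the \emph{top} and put $\P[H]=\prod_i\P[B_i]$. By the inversion formula for heaps \cite{CF,Vie}, for finite $\A$ and $B\in\A$ we have the identity of formal power series
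\begin{equation}\label{eq:heaps}
\sum_{\substack{\text{pyramids in }\A\\ \text{with top }B}}\ \prod_i z_{B_i}
=\frac{z_B\,Z_{\A\setminus N[B]}(z)}{Z_\A(z)}
=-z_B\frac{\partial}{\partial z_B}\log Z_\A(z).
\end{equation}
The next estimate is in the spirit of Kolipaka and Szegedy \cite{KS}.

\begin{lemma}\label{lemma:count}
Suppose $\B$ has slack $\epsilon>0$, and define $\delta>0$ by $(1+\delta)^2=1+\epsilon$. For all $B\in\B$ and $m\geq 1$, the sum of $\P[H]$ over the pyramids of size $m$ that contain $B$ is at most $m\delta^{-1}(1+\delta)^{-m}$.
\end{lemma}

\begin{proof}
All these pyramids lie in some finite $\A$. Write $-\log Z_\A=\sum_{\mathbf n}c_{\mathbf n}z^{\mathbf n}$. By \eqref{eq:heaps}, exactly $n_Ac_{\mathbf n}$ pyramids have multiplicity vector $\mathbf n$ and top $A$. So if $|\mathbf n|=m$ and $n_B\geq 1$, at least a $1/m$ fraction of the pyramids with multiplicity vector $\mathbf n$ have top $B$.

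It therefore suffices to show that the series \eqref{eq:heaps} is at most $1/\delta$ at the point $z_A=(1+\delta)\P[A]$. By \ref{S1}, it converges there to the middle expression of \eqref{eq:heaps}. Also by \ref{S1}, $Z_\A$ stays positive when the single weight $z_B$ is multiplied by $1+\delta$. This says that $Z_\A(z)-\delta z_BZ_{\A\setminus N[B]}(z)>0$, which is the required bound.
\end{proof}

\subsection{Reduction to bounded CSPs}

\begin{lemma}\label{lemma:bounded}
Let $\B\colon X\to^? q$ be a Borel CSP with $\de(\B)\leq d$ and positive slack. There are a Borel set $X'\subseteq X$, a bounded Borel CSP $\B'\colon X'\to^? m$, and Borel maps $\pi\colon X\to X'$ and $g\colon X\times m\to q$ with the following properties. The CSP $\B'$ has positive slack, $\de(\B')\leq d$, and $G_{\B'}\subseteq G_\B$. If $f'$ solves $\B'$, then $x\mapsto g(x,f'(\pi(x)))$ solves $\B$.
\end{lemma}

\begin{proof}
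Fix $\delta>0$. We first note that there is $m=m(d,\delta)$ such that, for any nonnegative functions $h_0,\ldots,h_d$ on a finite uniform probability space, there are points $a_0,\ldots,a_{m-1}$ with
\begin{equation}\label{eq:list}
\frac1m\sum_j h_i(a_j)\leq(1+\delta)\,\E h_i\qquad\text{for all }i.
\end{equation}
Indeed, we may assume $\E h_i=1$. The event $\max_i h_i\leq C$ has probability at least $1-(d+1)/C$, so for large $C=C(d,\delta)$, each $h_i$ has conditional mean at most $1+\delta/2$ on it. Sample the $a_j$ independently from this event and apply Chebyshev's inequality.

Call two points of $X$ equivalent if they belong to exactly the same constraints. Each class is finite and belongs to at most $d+1$ constraints, and each domain is a union of at most $2^d$ classes. Let $\pi$ pick one point of each class in a Borel way, and let $X'$ be its image.

Regard each class $S$ as one random variable, initially uniform on $q^S$. Take a finite Borel coloring of the classes in which classes in a common domain get different colors. Going through the colors in turn, replace the distribution of each $S$ by that of a random entry of a list $a^S_0,\ldots,a^S_{m-1}$ satisfying \eqref{eq:list}. Here the $h_i$ are the current probabilities of the constraints involving $S$, conditioned on the value of $S$. In total, the probability of a constraint grows by a factor of at most $(1+\delta)^{2^d}$.

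Put $g(x,j)=a^S_j(x)$ for $x\in S$, and let $\B'$ consist of the constraints of $\B$ rewritten in terms of the indices $j$. The dependency graph is unchanged, so $\B'$ has positive slack if $\delta$ is small.
\end{proof}

\section{Proofs of the main results}

The argument of \cite{BW} colors the sets $U_0,\ldots,U_s$ one at a time and loses a factor of $e(\de+1)$ at each stage. We keep this outline but track a different quantity, the load, for which the loss is polynomial in the width (\S\ref{sec:load}). We then pass to an auxiliary CSP whose load is exponentially small in its width (\S\ref{sec:amplify}), so that these losses become negligible.

\subsection{A Borel LLL for CSPs of small load}\label{sec:load}

Let $\CC\colon X\to^? q$ be a CSP. For a partial coloring $f$ of $X$, let $\P[B\mid f]$ be the probability that a uniformly random extension of $f$ violates $B$. For every $x\in X$, colored or not, set
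\[
L_f(x)=\sum_{B\in\CC\,:\,x\in\dom(B)}\P[B\mid f].
\]
The \emph{load} of $\CC$ is $\sup_x L_\varnothing(x)$. The next lemma is inspired by the fractional hitting sets of Harris and Srinivasan \cite{HS}. We prove it by adapting the classical induction behind the LLL.

\begin{lemma}\label{lemma:step}
Let $\CC$ have width at most $K$, and let $f$ be a partial coloring with $L_f(x)\leq\eta$ for all $x$, where $\eta>0$. For every finite set $U$ of uncolored points, there is $g\colon U\to q$ with $L_{f\cup g}(x)<4K^2\eta$ for all $x$.
\end{lemma}

\begin{proof}
Choose $g$ uniformly at random and put $w_B=\P[B\mid f\cup g]/(4K^2\eta)$. Then $w_B$ depends only on the values of $g$ on $\dom(B)$, and $\E w_B=\P[B\mid f]/(4K^2\eta)$. Let $Y$ be the union of the domains that meet $U$. This set is finite, and $L_{f\cup g}=L_f$ outside it. Let $I$ be the finite set of pairs $(x,B)$ with $x\in Y\cap\dom(B)$. For $J\subseteq I$, define
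\[
F(J)=\E\prod_{x\in Y}\Big(1-\sum_{B\,:\,(x,B)\in J}w_B\Big)_+,
\]
where $t_+=\max\{t,0\}$. It is enough to show that $F(I)>0$, since any $g$ for which all the factors are positive is as desired. As $F(\varnothing)=1$ and $\E w_B\leq 1/4$, this follows from the inequality
\begin{equation}\label{eq:induction}
F(J\cup\{(x,B)\})\geq(1-2\E w_B)\,F(J)\qquad\text{for }(x,B)\in I\setminus J,
\end{equation}
which we prove by induction on $|J|$.

Let $J'$ consist of the pairs $(x',B')\in J$ with $\dom(B')\cap\dom(B)=\varnothing$. The domain of $B$ has at most $K$ points, and each constraint appears in at most $K$ pairs. Hence
\[
\sum_{(x',B')\in J\setminus J'}2\E w_{B'}\leq\frac{2K^2\eta}{4K^2\eta}=\frac12.
\]
Adding the pairs of $J\setminus J'$ to $J'$ one by one, we get $F(J)\geq F(J')/2$ from the inductive hypothesis.

Adding $(x,B)$ to $J$ lowers the factor indexed by $x$ by at most $w_B$ and leaves the others unchanged. No pair in $J'$ has first coordinate $x$, so the product of those other factors is at most the product defining $F(J')$. The latter product is independent of $w_B$. Therefore
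\[
F(J)-F(J\cup\{(x,B)\})\leq\E w_B\cdot F(J')\leq 2\E w_B\cdot F(J),
\]
which proves \eqref{eq:induction}.
\end{proof}

\begin{tcolorbox}
\begin{theo}[Borel LLL with small load]\label{theo:load}
Let $\CC$ be a Borel CSP of width at most $K$ with $\si(G_\CC^2)\leq s<\infty$. If the load of $\CC$ is at most $(4K^2)^{-s-1}$, then $\CC$ has a Borel solution.
\end{theo}
\end{tcolorbox}

\begin{proof}
Let $U_0,\ldots,U_s$ witness $\si(G_\CC^2)\leq s$. We color these sets in order. Suppose $f$ is a Borel coloring of $U_0\cup\dots\cup U_{i-1}$ with $L_f\leq(4K^2)^{i-s-1}$. For each component $U$ of $G_\CC^2[U_i]$, choose in a Borel way a coloring $g_U$ given by Lemma~\ref{lemma:step} for $f$ and $U$. Let $f'$ be the union of $f$ and all the $g_U$.

The value $L_{f'}(x)$ depends only on the colors of $x$ and its $G_\CC$-neighbors. These points form a clique in $G_\CC^2$, so they meet at most one component $U$. It follows that $L_{f'}(x)<(4K^2)^{i-s}$ for all $x$. After stage $s$, every point is colored and $L_{f'}(x)<1$ for all $x$. But now $L_{f'}(x)$ is the number of violated constraints involving $x$.
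\end{proof}

\subsection{From Shearer's condition to small load}\label{sec:amplify}

We use the resampling tables of Moser and Tardos \cite{MT}. Restricting attention to witnesses of intermediate size is a device from deterministic and parallel versions of their algorithm \cite{MT,CGH,HH}. Resampling tables also underlie the Borel results of \cite{CGMPT,BY2}.

\begin{lemma}\label{lemma:amplify}
For all $d$, $\ell\geq 1$ and $\epsilon>0$, there are $\gamma$, $K_0>0$ with the following property. Let $\B\colon X\to^? q$ have dependency degree at most $d$, width at most $\ell$, and slack $\epsilon$. For every integer $K\geq K_0$, there is a CSP $\B_K\colon X\to^? q^K$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item every domain in $\B_K$ is connected in $G_\B$ and has at most $K$ points, and $\de(\B_K)$ is bounded in terms of $d$ and $K$;
\item the load of $\B_K$ is at most $e^{-\gamma K}$;
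\item given a proper $(d+1)$-coloring of the dependency graph of $\B$, any solution to $\B_K$ can be turned into a solution to $\B$ in $O(K)$ deterministic rounds on $G_\B$.
\end{enumerate}
If $\B$ is Borel, then so is $\B_K$, and a Borel solution to $\B_K$ yields a Borel solution to $\B$.
\end{lemma}

\begin{proof}
We view a coloring $\omega\colon X\to q^K$ as a table with entries $\omega(x,0),\ldots,\omega(x,K-1)$, padded with zeros. A pyramid $H=(B_1,\ldots,B_m)$ \emph{occurs} in $\omega$ if, for every $i$, the constraint $B_i$ is violated by
\[
x\mapsto\omega\big(x,\ |\{j<i: x\in\dom(B_j)\}|\big).
\]
This does not depend on the sequence representing $H$. Different terms read different entries, so for $m\leq K$, the pyramid occurs in a random table with probability $\P[H]$.

Let $k=\lfloor K/(\ell(d+1))\rfloor$. For each pyramid $H$ of size between $k$ and $(d+1)k$, let $\B_K$ contain the constraint with domain $\bigcup_i\dom(B_i)$ that forbids $H$ to occur. Then (i) is clear. A point belongs to at most $d+1$ constraints of $\B$, so Lemma~\ref{lemma:count} bounds the load by $(d+1)\delta^{-1}\sum_{m\geq k}m(1+\delta)^{-m}$. This gives (ii).

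For (iii), let $\omega$ solve $\B_K$. Give each point a counter $c(x)$, initially $0$, and call $x\mapsto\omega(x,c(x))$ the current coloring. At step $t=1,\ldots,(d+1)k$, \emph{resample} every currently violated constraint of color $t\bmod(d+1)$, that is, increase the counters on its domain by $1$.

The \emph{history} of a resampling is the smallest set of resamplings that contains it and, with each member, contains all earlier resamplings whose domains meet the domain of that member. Listed chronologically, a history is a pyramid that occurs in $\omega$. We claim that all histories have size less than $k$. Otherwise, consider an earliest resampling whose history has size at least $k$, and let $B$ be its constraint. Apart from its top, this history is the union of the histories of the latest previous resamplings of the members of $N[B]$. Its size is thus at most $1+(d+1)(k-1)\leq(d+1)k$, contradicting the choice of $\omega$.

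If $B$ is resampled at step $t>d+1$, then some member of $N[B]$ was resampled during the preceding $d+1$ steps, since otherwise $B$ would have been satisfied at step $t-d-1$ and ever since. So a resampling at step $t$ has a history of size at least $\lceil t/(d+1)\rceil$. Hence nothing is resampled in the last $d+1$ steps, and the final coloring solves $\B$. All these operations preserve Borelness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:shearer}]
By Lemma~\ref{lemma:bounded}, we may assume that $\B$ is bounded. Take $\gamma$ and $K_0$ from Lemma~\ref{lemma:amplify}. By hypothesis, there is $K\geq K_0$ such that $s=\si(G_\B^{2K})$ satisfies $(s+1)\log(4K^2)\leq\gamma K$. Since $G_{\B_K}^2\subseteq G_\B^{2K}$, Theorem~\ref{theo:load} gives a Borel solution to $\B_K$, and hence to $\B$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}

Case (i) follows from Theorem~\ref{theo:shearer} and \ref{S2}. In case (ii) there may be no slack. The next lemma creates some by eliminating variables, which reduces this case to Theorem~\ref{theo:shearer} as well.

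\begin{lemma}\label{lemma:endpoint}
Let $\B\colon X\to^? q$ have width at most $\ell$, $\de(\B)\leq d$, and $\pr(\B)\leq p^*_d$, where $d\geq 3$. There is a CSP $\B'\colon X\to^? q$ of width at most $2\ell$, with $\de(\B')\leq 4d$, $G_{\B'}\subseteq G_\B^2$, and slack $\epsilon(q,\ell,d)>0$, whose solutions can be turned into solutions to $\B$. The construction and the conversion preserve Borelness, and for finite $\B$ they take $O(\log^* n)$ rounds.
\end{lemma}

\begin{proof}
Put $\alpha=1/d$ and $p=p^*_d=\alpha(1-\alpha)^{d-1}$. We denote the constraints of $\B$ by $u$, $v$, $w$, and all graph terminology refers to the dependency graph of $\B$. Take a maximal matching among the edges that lie in no triangle. Call the two ends of a matching edge \emph{partners}.

\smallskip
\emph{The construction.} For partners $u$, $v$, the set $E=\dom(u)\cap\dom(v)$ meets no other domain. Let $\phi_u$ be the probability that $u$ is violated given the colors on $\dom(u)\setminus E$, and define $\phi_v$ likewise. These are independent random variables with means at most $p$. Replace $u$ and $v$ by three constraints, which forbid the following events:
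\[
B_u:\ \phi_u\geq 1-\alpha,\qquad B_v:\ \phi_v\geq 1-\alpha,\qquad B_{uv}:\ \phi_u,\phi_v<1-\alpha\ \text{ and }\ \phi_u+\phi_v\geq 1.
\]
Their domains are $\dom(u)\setminus E$, $\dom(v)\setminus E$, and the union of these two sets. For unmatched $u$, keep $B_u=u$. This defines $\B'$. Under a solution to $\B'$ we have $\phi_u+\phi_v<1$, so each set $E$ can be recolored to satisfy both $u$ and $v$. It remains to find the slack.

For partners $u$, $v$, let $m_u=\E[\phi_u\mathbf 1_{\phi_u<1-\alpha}]$, and define $m_v$ likewise. By Markov's inequality,
\begin{equation}\label{eq:single}
\P[B_u]\leq(p-m_u)/(1-\alpha).
\end{equation}
Let $t_0=\alpha/p=(1-\alpha)^{-(d-1)}$. Since $\alpha/(1-\alpha)\leq 1/2$, the same bound for $v$ gives $1-t_0\P[B_v]\geq\max\{1/2,\,m_v/p\}$. On the event $B_{uv}$ we have $\alpha<\phi_u<1-\alpha$, and so $\phi_u\phi_v\geq\phi_u(1-\phi_u)>\alpha(1-\alpha)$. Thus, if $\P[B_{uv}]>0$, then $\P[B_{uv}]<m_um_v/(\alpha(1-\alpha))$, and
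\begin{equation}\label{eq:strict}
\P[B_u]+\frac{t_0\P[B_{uv}]}{1-t_0\P[B_v]}<\frac{p-m_u}{1-\alpha}+\frac{m_u}{1-\alpha}=\frac{p}{1-\alpha}.
\end{equation}
The three probabilities are multiples of $q^{-2\ell}$. Hence the gap in \eqref{eq:strict} is at least a positive constant depending only on $q$, $\ell$, and $d$.

\smallskip
\emph{The induction.} Let $\xi>0$ be small in terms of $q$, $\ell$, $d$. Put $\epsilon=\xi^2$ and
\[
h=(1+\epsilon)\,p\,(1-\alpha-\xi)^{-(d-1)}=\alpha+\xi+O(\xi^2).
\]
Note that $h\geq\alpha+\xi$ by the formula for $p^*_d$ as a maximum. Take any weights $0\leq z_u\leq(1+\epsilon)\P[B_u]$ and $0\leq z_{uv}\leq(1+\epsilon)\P[B_{uv}]$. For finite $S\subseteq\B$, let $Z(S)=Z_\A(z)$, where $\A$ consists of the constraints of $\B'$ with all indices in $S$. Since weights may be zero, it suffices to prove that $Z(S)>0$ for all $S$.

For $u\in S$, let $a(u,S)=1-Z(S)/Z(S-u)$, and let $\deg_S(u)$ count the neighbors of $u$ in $S$ other than its partner. We prove by induction on $|S|$ that $Z(S)>0$ and:
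\begin{enumerate}[label=(\alph*)]
\item if $u$ is unmatched and $\deg_S(u)\leq d-2$, then $a(u,S)\leq\alpha-\alpha^2/2$;
\item if $u$ is matched and $\deg_S(u)\leq d-2$, then $a(u,S)\leq\alpha+\xi$;
\item if $u$ is unmatched and $\deg_S(u)\leq d-1$, then $a(u,S)\leq h$.
\end{enumerate}
By (b) and (c), if a vertex of a smaller set has a non-partner neighbor outside that set, then deleting this vertex multiplies $Z$ by at most $1/(1-h)$.

Obtain $S_1$ from $S-u$ by deleting the non-partner neighbors of $u$ one at a time. Then $\rho=Z(S_1)/Z(S-u)$ is at most $(1-h)^{-\deg_S(u)}$. If $u$ has no partner in $S$, then $Z(S)=Z(S-u)-z_uZ(S_1)$, so $a(u,S)=\rho Q$ with $Q=z_u$. If $u$ has a partner $v\in S$, then
\begin{align*}
Z(S)&=Z(S-u)-z_uZ(S_1)-z_{uv}Z(S_1\setminus N[v]),\\
Z(S_1)&=Z(S_1-v)-z_vZ(S_1\setminus N[v]).
\end{align*}
In this case $a(u,S)=\rho Q$, where
\[
Q=z_u+\frac{t\,z_{uv}}{1-t\,z_v}\qquad\text{and}\qquad t=\frac{Z(S_1\setminus N[v])}{Z(S_1-v)}\leq(1-h)^{-(d-1)}=t_0+O(\xi).
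\]
For unmatched $u$, we have $Q\leq(1+\epsilon)p$. For matched $u$, we have $Q\leq(1+\epsilon)p/(1-\alpha)$: this follows from \eqref{eq:single} when $Q=z_u$, and from the uniform gap in \eqref{eq:strict} otherwise.

In all cases $a(u,S)\leq\alpha/(1-\alpha)+O(\xi)<1$, so $Z(S)>0$. In case (a), we get $a(u,S)\leq\alpha(1-\alpha)+O(\xi)$, which suffices. In case (b),
\[
a(u,S)\leq\frac{(1+\epsilon)p}{(1-\alpha)(1-h)^{d-2}}=\alpha+\frac{d-2}{d-1}\,\xi+O(\xi^2)\leq\alpha+\xi.
\]
In case (c), if all neighbors of $u$ in $S$ are matched, then (b) gives $\rho\leq(1-\alpha-\xi)^{-(d-1)}$, so $a(u,S)\leq h$. Otherwise, $u$ has an unmatched neighbor $w\in S$, and $uw$ lies in a triangle by the maximality of the matching. Delete $w$ last when forming $S_1$. At that moment the other two vertices of the triangle are absent, so (a) applies to $w$. Therefore
\[
a(u,S)\leq\frac{(1+\epsilon)p}{(1-h)^{d-2}(1-\alpha+\alpha^2/2)}=\frac{\alpha(1-\alpha)}{1-\alpha+\alpha^2/2}+O(\xi)\leq\alpha\leq h.\qedhere
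\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}

Given $p>p^*_d$, take $q$ with $p^*_d+1/q\leq p$. Let $X$ be the complete rooted tree of height $q-1$ in which each non-leaf has $d-1$ children. For each vertex $v$ at height $j$ above the leaves, forbid the event that $f(v)\leq j$ while $f(u)\geq j$ for all children $u$ of $v$. The dependency degree is at most $d$, and this event has probability $\frac{j+1}{q}(1-\frac jq)^{d-1}\leq p^*_d+\frac1q$. By induction on $j$, a solution satisfies $f(v)\geq j+1$ at height $j$. This is impossible at the root.

For the second example, fix an irrational $\beta$. On $\{x\in\mathbb R/\mathbb Z: 2x\notin\mathbb Z\beta\}$, join $x$ to $-x$ and to $\beta-x$. All components are two-way infinite paths. Let $\B$ be the CSP on the edges that asks for an orientation with no sink. Then $\de(\B)=2$ and $\pr(\B)=1/4$, and $\asi(G_\B)\leq 1$ by \cite{BY1}.

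Suppose $\B$ has a Borel solution. Each path has at most one source, so the paths with a source form a Lebesgue null set. Every other path is oriented consistently. Let $A$ be the set of $x$ whose edge to $-x$ is outgoing. Modulo null sets, $A$ is invariant under $x\mapsto x+\beta$, so it is null or conull. But modulo null sets, $x\mapsto-x$ maps $A$ onto its complement, a contradiction.\qed

\subsection{From small load to \LOCAL{} algorithms}

We now prove Theorem~\ref{theo:local}. By Lemma~\ref{lemma:endpoint}, it is enough to treat CSPs $\B$ with slack $\epsilon$. We follow the freezing and shattering strategy of Beck \cite{Beck} and Fischer and Ghaffari \cite{FG}. As stressed in \cite{GHMN}, failures at distant points of such a process need not be independent, so we control them with a supermartingale.

One pass of freezing is not enough in our range. We use a first pass to make the postponed points sparse in large balls, group these points into blocks, and color the blocks in a second pass. Local sparsity of the problematic points is also exploited, in a different way, in \cite{FGHMN}.

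Let $G=G_\B$, which has maximum degree at most $\Delta=\ell(d+1)$. All distances, diameters, and balls refer to $G$. Let $\CC=\B_K$ and $\gamma$ be given by Lemma~\ref{lemma:amplify}, where $K$ is a large constant. Let $r=\lfloor cK\rfloor$, where $c=c(\gamma,\Delta)\in(0,1]$ is so small that $r$-balls have at most $e^{\gamma K/4}$ points. In \S\ref{sec:two}, asymptotic notation refers to $K\to\infty$.

\subsubsection{Sweeps}

A \emph{sweep} takes as input a partial coloring $f$ for $\CC$, parameters $\lambda>1$ and $\theta$, $T>0$, and an ordered family of disjoint sets of uncolored points, called \emph{blocks}, each of diameter at most $r$. Initially all blocks are \emph{waiting}. As the sweep proceeds, $f$ is extended and some blocks are \emph{postponed}.

At any moment, the \emph{weight} of $B\in\CC$ is $\P[B\mid f]\,\lambda^{u(B)}$, where $u(B)$ is the number of waiting blocks that meet $\dom(B)$. Let $W(S)$ be the total weight of the constraints whose domains meet $S$. Define
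\[
M(x)=W(\Ball(x,r))+(1-1/\lambda)\,\theta\,\nu(x),
\]
where $\nu(x)$ is the number of postponed blocks contained in $\Ball(x,r)$. Note that $L_f(x)\leq M(x)$. Call $x$ \emph{alarmed} if $M(x)\geq T$. Put $b=\theta/(\lambda-\sqrt\lambda)$. Each block $P$ is treated once, in order, as follows.
\begin{enumerate}
\item If some alarmed point is within distance $2K$ of $P$, do nothing. The block stays waiting.
\item Otherwise, if $W(P)>\theta$, postpone $P$. It stays uncolored but stops waiting.
\item Otherwise, $P$ stops waiting and is colored. Its coloring is chosen uniformly among those that make the new value of $W(P)$ at most $b$.
\end{enumerate}

\begin{lemma}\label{lemma:sweep}
The sweep is well defined. Suppose that $b\leq T$ and that initially $M(x)\leq T/2$ for all $x$. Then $M(x)\leq 2T$ for all $x$ at all times. Moreover, if the points of a set $S$ are at pairwise distance more than $5K$, then they all become alarmed with probability at most $\exp\big(-|S|\,T\log\lambda/(4b)\big)$.
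\end{lemma}

\begin{proof}
Suppose that in rule (3) we colored $P$ uniformly at random. The expected new weight of each constraint meeting $P$ would be $1/\lambda$ times its old weight. By Markov's inequality, the new value of $W(P)$ would be at most $b$ with probability at least $1-\theta/(\lambda b)=1/\sqrt\lambda$. So rule (3) can be carried out, and under it, the expected new weight of each such constraint is at most $1/\sqrt\lambda$ times its old weight.

Treating $P$ can change $M(x)$ only if $x$ is within distance $r+K\leq 2K$ of $P$. Hence $M(x)$ never changes once $x$ is alarmed. Rule (2) does not increase $M(x)$: if $\nu(x)$ grows, then $P\subseteq\Ball(x,r)$, and $W(\Ball(x,r))$ drops by $(1-1/\lambda)W(P)>(1-1/\lambda)\theta$.

Under rule (3), $M(x)$ changes by $V'-V$, where $V$ and $V'$ are the old and new total weights of the constraints that meet both $P$ and $\Ball(x,r)$. We have $0\leq V'\leq b$, which shows that $M(x)\leq T+b\leq 2T$ at all times. Conditionally on the past, we also have $\E V'\leq V/\sqrt\lambda$. Let $\beta=\log\lambda/(2b)$, so that $e^{\beta b}=\sqrt\lambda$. Then
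\[
\E e^{\beta V'}\leq 1+\beta e^{\beta b}\,\E V'\leq 1+\beta V\leq e^{\beta V}.
\]
Each block is within distance $2K$ of at most one point of $S$. Hence $\exp(\beta\sum_{x\in S}M(x))$ is a supermartingale. Its initial value is at most $e^{\beta T|S|/2}$, and if all of $S$ becomes alarmed, its final value is at least $e^{\beta T|S|}$. Markov's inequality finishes the proof.
\end{proof}

\subsubsection{Two sweeps}\label{sec:two}

In the \emph{first sweep}, start from the empty coloring, use all singletons as blocks, and set
\[
\lambda=e^{\gamma/4},\qquad\theta=e^{-\gamma K/2},\qquad T=K^{3/2}\theta.
\]
Initially $M(x)\leq e^{\gamma K/4}\lambda^Ke^{-\gamma K}=\theta$, and $b=O(\theta)$, so Lemma~\ref{lemma:sweep} applies. Afterward, $L_f\leq 2K^{3/2}e^{-\gamma K/2}$ everywhere, and the set $F$ of postponed points has $O(K^{3/2})$ points in every $r$-ball.

Next, take a maximal family of disjoint subsets of $F$, each of size $\lceil K^{3/4}\rceil$ and diameter at most $r/2$. These sets and the remaining singletons of $F$ are the new blocks.

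We claim that every domain in $\CC$ meets $O(K^{3/4})$ new blocks. Consider a ball of radius $\lfloor r/4\rfloor$. By maximality, it contains fewer than $\lceil K^{3/4}\rceil$ singleton blocks. Every large block that meets it lies in the concentric $r$-ball, so there are $O(K^{3/2}/K^{3/4})$ of those. Finally, a domain is connected and has at most $K$ points, so it is covered by a walk of length less than $2K$, and hence by $O(1)$ balls of radius $\lfloor r/4\rfloor$. This proves the claim.

In the \emph{second sweep}, use the new blocks and set
\[
\lambda=K^2,\qquad\theta=T=e^{-\gamma K/5}.
\]
By the claim, $\lambda^{u(B)}=e^{o(K)}$ for all $B$. Thus initially $M(x)\leq e^{-\gamma K/4+o(K)}\leq T/2$. Also $T/b=K^2-K$, so Lemma~\ref{lemma:sweep} applies again. This time no block is postponed, because if rule (1) does not apply to $P$, then $W(P)\leq M(x)<T=\theta$ for any $x\in P$.

Let $f$ be the resulting partial coloring, $Y$ the set of uncolored points, and $A$ the set of points alarmed in at least one sweep. We have shown:
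\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $L_f(x)\leq 2e^{-\gamma K/5}$ for all $x$.
\item\label{P2} Every point of $Y$ is within distance $3K$ of $A$.
\item\label{P3} There is $\sigma=\exp(-\Omega(K^{3/2}))$ such that $\P[S\subseteq A]\leq\sigma^{|S|}$ whenever the points of $S$ are at pairwise distance more than $5K$.
\end{enumerate}
For \ref{P3}, sum over the $2^{|S|}$ ways to divide $S$ between the sweeps, and apply Lemma~\ref{lemma:sweep} to the second sweep conditionally on the outcome of the first.

Let $D=\Delta^{17K+1}$, which bounds the size of a $17K$-ball. We now fix $K$ so large that the above estimates hold, $eD\sigma\leq 1/e$, and $2e^{-\gamma K/5}\leq 1/(8K)$. From here on, implied constants may depend on $K$.

\subsubsection{Completing the solution}

Let $t=\lceil 3\log n\rceil$ and $N=tD=O(\log n)$. We claim that with probability at least $1-n^{-2}$, all components of $G^K[Y]$ have at most $N$ points.

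Given a component $C$, consider the points of $A$ within distance $3K$ of $C$, and let $S$ be a maximal subset of them with pairwise distances more than $5K$. By \ref{P2}, every point of $C$ is within distance $8K$ of $S$. So $G^{17K}[S]$ is connected and $|C|\leq D|S|$. If $|C|>N$, then $S$ has a $t$-element subset that is connected in $G^{17K}$. That graph has at most $n(eD)^t$ connected $t$-element sets, so \ref{P3} bounds the probability by $n(eD\sigma)^t\leq n^{-2}$.

By \ref{P1}, the constraints whose domains miss $Y$ are satisfied. Substituting $f$ into the others gives a CSP $\CC'$ on $Y$ with width at most $K$, bounded dependency degree, and load at most $1/(8K)$. By \ref{S3} with $x_B=4\P[B\mid f]$, it has slack $1$. Apply Lemma~\ref{lemma:amplify} to $\CC'$ with $K'=\lceil\log^2N\rceil$. For large $n$, this gives a CSP $\CC''$ of width at most $K'$ and load $e^{-\Omega(K')}$. The components of $G_{\CC''}$ have at most $N$ points.

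We use the network decomposition theorem \cite{RG,GGR}: if the components of a graph have at most $N$ vertices, and the vertices carry distinct $O(\log n)$-bit identifiers, then in $(\log N)^{O(1)}\log^*n$ deterministic rounds one can partition the vertices into $O(\log N)$ sets whose induced components have diameter $(\log N)^{O(1)}$ in the graph. Applied to $G_{\CC''}^2$, it gives sets $U_0,\ldots,U_s$ with $s=O(\log N)$. For large $n$, the load of $\CC''$ is at most $(4K'^2)^{-s-1}$. We can therefore run the proof of Theorem~\ref{theo:load}, with each component $U$ collecting its neighborhood and finding $g_U$ by exhaustive search. Lemma~\ref{lemma:amplify}(iii) turns the result into a solution to $\CC'$. Together with $f$ it solves $\CC$, and one more use of Lemma~\ref{lemma:amplify}(iii) solves $\B$.

It remains to count the rounds before this last phase. Random identifiers from $n^4$ are distinct with probability at least $1-n^{-2}$. Using them, compute a proper coloring of $G^{20K}$ with $O(1)$ colors in $O(\log^*n)$ rounds. Order the blocks by the color of their point of least identifier. Treating a block involves only data within distance $5K$ of it, so blocks of one color can be treated simultaneously, and a sweep takes $O(1)$ rounds. The maximal family of subsets of $F$ is found in the same way: color by color, each unused point of $F$ forms a new set containing itself if it can. All random choices are uniform on sets of bounded size, so finite random labels suffice.

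The total running time is $(\log N)^{O(1)}\log^*n=(\log\log n)^{O(1)}$, and the failure probability is at most $2n^{-2}\leq 1/n$. Instances with $n$ bounded are solved by exhaustive search. This proves Theorem~\ref{theo:local}.\qed

\subsection{Proof of Theorem~\ref{theo:meas}}

By Theorems~\ref{theo:main} and~\ref{theo:shearer}, every finite subfamily of $\B$ has a solution, so $\B$ has one by compactness. Given a compatible Polish topology, \cite[Theorem 4.8(b)]{CJMST} provides a $G_\B$-invariant comeager Borel set on which $\asi\leq 1$. The same two theorems give a Borel solution on this set. Combined with any solution on the complement, it is Baire-measurable.

For measures, we use Bernshteyn's transfer theorem \cite[Theorem 2.14]{Ber}: if a locally checkable problem has randomized \LOCAL{} complexity $o(\log n)$ on a class of finite structured graphs on which it is solvable, then it has a $\mu$-measurable solution on every bounded degree Borel structured graph whose finite induced subgraphs lie in that class.

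Solving a bounded CSP $\B$ is such a problem on $G_\B$, with the constraints recorded as the structure; see \cite[\S5.D]{Ber} or \cite[\S3.3]{BW}. Passing to an induced subgraph only deletes constraints, which preserves the hypotheses of Theorem~\ref{theo:local}. In view of \ref{S2}, this settles the case of bounded $\B$. If $\B$ is unbounded, then it has positive slack. Apply Lemma~\ref{lemma:bounded} and take a $\pi_*\mu$-measurable solution $f'$ to $\B'$. Then $x\mapsto g(x,f'(\pi(x)))$ is a $\mu$-measurable solution to $\B$.\qed

\section{Application to independent complete sections}

\begin{proof}[Proof of Corollary~\ref{corl:sections}]
Let $k=4\Delta$. As in \cite[\S4.3]{BW}, use \cite[Lemma 7.3]{KM} to find a maximal Borel family of disjoint $G_2$-connected sets of size $k$. Every component of $G_2$ contains a member of the family. At one point of each member, place a variable with range $k$ that selects a vertex of that member. For each $G_1$-edge between different members, forbid the selection of both of its ends. This gives a Borel CSP $\B$ with $\pr(\B)\leq k^{-2}$ and $G_\B\subseteq H^{2k}$, so $\asi(G_\B)<\infty$.

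We verify the slack as in the finite case \cite{BFPS}. By the Fern\'andez--Procacci criterion \cite{FP}, a constant weight $z$ satisfies Shearer's condition if, for some $y>0$ and every $B$, we have $z\sum_Iy^{|I|}\leq y$, where $I$ ranges over the independent subsets of $N[B]$. Here the neighbors of $B$ are covered by two cliques of size at most $k\Delta-1$. For $y=1/(k\Delta)=4k^{-2}$, the sum is therefore at most $y+(2-y)^2<4$. So $\B$ has positive slack, and Theorem~\ref{theo:shearer} gives a Borel solution. The selected vertices form the desired set.
\end{proof}

\begin{thebibliography}{CGMPT16}
\small
\bibitem[Bec91]{Beck} J. Beck, \emph{An algorithmic approach to the Lov\'asz local lemma. I}, Random Structures Algorithms \textbf{2} (1991).
\bibitem[Ber23]{Ber} A. Bernshteyn, \emph{Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics}, Invent. Math. \textbf{233} (2023).
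\bibitem[BBW26]{BBW} A. Bernshteyn, M. Bowen, and F. Weilacher, \emph{Measurable matchings in unbalanced graphs}, arXiv:2606.11558.
\bibitem[BW23]{BW} A. Bernshteyn and F. Weilacher, \emph{Borel versions of the Local Lemma and LOCAL algorithms for graphs of finite asymptotic separation index}, arXiv:2308.14941.
\bibitem[BY23]{BY1} A. Bernshteyn and J. Yu, \emph{Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.
\bibitem[BY24]{BY2} A. Bernshteyn and J. Yu, \emph{Borel Local Lemma: arbitrary random variables and limited exponential growth}, arXiv:2412.11571.
\bibitem[BFPS11]{BFPS} R. Bissacot, R. Fern\'andez, A. Procacci, and B. Scoppola, \emph{An improvement of the Lov\'asz local lemma via cluster expansion}, Combin. Probab. Comput. \textbf{20} (2011).
\bibitem[Bra+16]{Bra} S. Brandt et al., \emph{A lower bound for the distributed Lov\'asz local lemma}, STOC 2016.
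\bibitem[CF69]{CF} P. Cartier and D. Foata, \emph{Probl\`emes combinatoires de commutation et r\'earrangements}, Lecture Notes in Math. \textbf{85}, Springer, 1969.
\bibitem[CGH13]{CGH} K. Chandrasekaran, N. Goyal, and B. Haeupler, \emph{Deterministic algorithms for the Lov\'asz local lemma}, SIAM J. Comput. \textbf{42} (2013).
\bibitem[CPS17]{CPS} K.-M. Chung, S. Pettie, and H.-H. Su, \emph{Distributed algorithms for the Lov\'asz local lemma and graph coloring}, Distrib. Comput. \textbf{30} (2017).
\bibitem[CJMST23]{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. \textbf{172} (2023).
\bibitem[CGMPT16]{CGMPT} E. Cs\'oka, \L. Grabowski, A. M\'ath\'e, O. Pikhurko, and K. Tyros, \emph{Borel version of the Local Lemma}, arXiv:1605.04877.
\bibitem[EL75]{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, Infinite and Finite Sets II, North-Holland, 1975.
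\bibitem[FP07]{FP} R. Fern\'andez and A. Procacci, \emph{Cluster expansion for abstract polymer models. New bounds from an old approach}, Comm. Math. Phys. \textbf{274} (2007).
\bibitem[FG17]{FG} M. Fischer and M. Ghaffari, \emph{Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy}, DISC 2017.
\bibitem[FGHMN26]{FGHMN} M. Flin, M. Ghaffari, M. M. Halld\'orsson, Y. Maus, and A. Nolin, \emph{LOCAL LLL in $\mathrm{poly}(\log\log n)$ rounds}, arXiv:2610.17133.
\bibitem[GGR21]{GGR} M. Ghaffari, C. Grunau, and V. Rozho\v{n}, \emph{Improved deterministic network decomposition}, SODA 2021.
\bibitem[GHMN26]{GHMN} M. Ghaffari, M. M. Halld\'orsson, Y. Maus, and A. Nolin, \emph{Robust shattering arguments}, arXiv:2606.27847.
\bibitem[HH17]{HH} B. Haeupler and D. G. Harris, \emph{Parallel algorithms and concentration bounds for the Lov\'asz local lemma via witness DAGs}, ACM Trans. Algorithms \textbf{13} (2017).
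\bibitem[HS14]{HS} D. G. Harris and A. Srinivasan, \emph{The Moser--Tardos framework with partial resampling}, arXiv:1406.5943.
\bibitem[KM04]{KM} A. S. Kechris and B. D. Miller, \emph{Topics in Orbit Equivalence}, Lecture Notes in Math. \textbf{1852}, Springer, 2004.
\bibitem[KST99]{KST} A. S. Kechris, S. Solecki, and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999).
\bibitem[KS11]{KS} K. Kolipaka and M. Szegedy, \emph{Moser and Tardos meet Lov\'asz}, STOC 2011.
\bibitem[Lac88]{Lac} M. Laczkovich, \emph{Closed sets without measurable matching}, Proc. Amer. Math. Soc. \textbf{103} (1988).
\bibitem[Lin92]{Lin} N. Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. \textbf{21} (1992).
\bibitem[MT10]{MT} R. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM \textbf{57} (2010).
\bibitem[RG20]{RG} V. Rozho\v{n} and M. Ghaffari, \emph{Polylogarithmic-time deterministic network decomposition and distributed derandomization}, STOC 2020.
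\bibitem[SS05]{SS} A. D. Scott and A. D. Sokal, \emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. \textbf{118} (2005).
\bibitem[She85]{She} J. B. Shearer, \emph{On a problem of Spencer}, Combinatorica \textbf{5} (1985).
\bibitem[Vie86]{Vie} G. X. Viennot, \emph{Heaps of pieces, I: basic definitions and combinatorial lemmas}, Lecture Notes in Math. \textbf{1234}, Springer, 1986.
\end{thebibliography}

\end{document}
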